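\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pc}{\mathcal{P}}
\DeclareMathOperator{\cl}{cl}

\begin{document}
\title[Unique continuation for periodic difference operators]{The optimal exponent of unique continuation for periodic difference operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how sparse a solution can be for every periodic difference equation of finite range on $\Z^d$. Let $k$ be the least codimension of a translated subtorus contained in the complex Fermi variety. We prove that every solution satisfies $|u(x)|\ge e^{-Cn}|u(0)|$ at no fewer than $n^k/C$ points of the cube of radius $n$, and that the exponent $k$ is attained. We deduce a Liouville theorem with optimal exponent on every periodic network, in every dimension.
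\end{abstract}
\maketitle

\section{Introduction}
For $\rho\ge0$, let $Q_\rho=[-\rho,\rho]^d\cap\Z^d$. Let $L$ act on functions $u\colon\Z^d\to\C^m$ by
\[
Lu(x)=\sum_{a\in\Z^d}L_a\,u(x+a),
\]
where the $L_a$ are complex matrices with $m$ columns, only finitely many of them nonzero. Every periodic operator of finite range on a $\Z^d$-periodic graph takes this form when the $m$ vertices of a fundamental domain are grouped together.

A nonzero solution of $Lu=0$ may vanish on most of the lattice. The problem of discrete unique continuation is to find the number of points of $Q_n$ at which it must be nonzero or, more precisely, not exponentially smaller than $|u(0)|$.

For the Laplacian on $\Z^2$, Buhovsky, Logunov, Malinnikova and Sodin~\cite{BLMS} proved that this number has order $n^2$. They deduced that a harmonic function bounded on a large enough portion of $\Z^2$ is constant, and observed that this fails on $\Z^3$. Bou-Rabee, Cooperman and Ganguly~\cite{BCG} extended their Liouville theorem to periodic planar graphs by a topological argument. On $\Z^d$, Wang~\cite{Wang} showed that a harmonic function with $u(0)\ne0$ is nonzero at $cn^2$ points of $Q_n$ if $d=3$, and at $cn^{d^2/(2d-1)}$ points if $d\ge4$. He also found the least Zariski dimension of the support, $\lfloor d/2\rfloor+1$, and conjectured that this is the true exponent. Schr\"odinger equations with nonperiodic potentials, which we do not treat, and a related recurrence on the simplex are studied in~\cite{LZ,Kr,Li,LSZ}.

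These results rely on planarity or on the shape of a particular stencil. For a general $L$ it is not even clear that the exponent should be an integer. For instance, the binomial coefficients modulo $2$ solve Pascal's recurrence over $\mathbb F_2$ and have about $n^{\log_23}$ nonzero values in $Q_n$.

We solve the problem for every $L$. The \emph{Fermi variety} of $L$ is
\[
V=\{z\in(\C^*)^d:\ker\widehat L(z)\neq0\},\qquad \widehat L(z)=\sum_aL_az^a .
\]
We assume $V\ne\emptyset$, since otherwise zero is the only solution on $\Z^d$. A \emph{torus coset} is a translate of a connected algebraic subgroup of $(\C^*)^d$; points are allowed. Set
\[
k(L)=\min\{\operatorname{codim}\Gamma:\ \Gamma\subseteq V\text{ is a torus coset}\}.
\]

\begin{theorem}\label{main}
Let $k=k(L)$.
\begin{itemize}
\item[(i)] There is $C=C(L)\geq 1$ such that, for every integer $n\ge1$ and every $u$ with $Lu=0$ on $Q_n$,
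\[
\#\{x\in Q_n:\ |u(x)|\ge e^{-Cn}|u(0)|\}\ge n^k/C .
\]
\item[(ii)] There is a solution on $\Z^d$ with $u(0)\ne0$ which is supported in finitely many cosets of a lattice of rank $k$. In particular, it has $O(n^k)$ nonzero values in $Q_n$.
\end{itemize}
\end{theorem}

Thus, over $\C$, no solution is sparser, by more than a constant factor, than the sparsest ones carried by sublattices. The next result illustrates how the exponent is computed. Given nonzero $a_1,\dots,a_d\in\C$, call a subset of $\{1,\dots,d\}$ a \emph{block} if it has three elements, or if it is a pair $\{i,l\}$ with $a_i^2=a_l^2$.

\begin{corollary}\label{nn}
Let $Lu(x)=\sum_ia_i\big(u(x+e_i)+u(x-e_i)\big)-\lambda u(x)$. Then $d-k(L)$ is the largest number of disjoint blocks, subject, when $\lambda\ne0$, to the condition that they do not cover $\{1,\dots,d\}$.
\end{corollary}

For $\lambda\neq0$ and equal $a_i$ the exponent is $\lfloor d/2\rfloor+1$, so Wang's conjecture is one instance of Theorem~\ref{main}. For $\lambda\neq0$ and distinct positive $a_i$ it is $d-\lfloor(d-1)/3\rfloor$.

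Our second theorem concerns \emph{periodic networks}: connected, locally finite graphs on $\Z^d\times\{1,\dots,m\}$ with positive symmetric conductances, invariant under translations. We regard functions on such a network as maps $\Z^d\to\C^m$.

\begin{theorem}\label{liouville}
Let $L$ be the Laplacian of a periodic network and $k=k(L)$. There is $c>0$ such that every harmonic function $u$ with
\[
\#\{x\in Q_n:\ |u(x)|>1\}\le c\,n^k\qquad\text{for all large }n
\]
is constant.
\end{theorem}

If $k<d$, Theorem~\ref{main}(ii) shows that this fails for large $c$, so the exponent is optimal.

Theorem~\ref{main} and Corollary~\ref{nn} are proved in Section~\ref{sec:uc}, and Theorem~\ref{liouville} in Section~\ref{sec:liou}. We first collect the algebraic facts that we need.

\subsection{Hilbert functions}
Let $\Pc_D$ be the space of polynomials on $\C^d$ of degree at most $D$. For $A\subseteq\C^d$, let $h_A(D)$ be the dimension of $\Pc_D|_A$. Let $\cl_D(A)$ be the common zero set of the elements of $\Pc_D$ that vanish on $A$. This set increases with $A$ and decreases with $D$, and
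\[
h_{\cl_D(A)}(D)=h_A(D)\le\#A,\qquad h_{A\cup A'}(D)\le h_A(D)+h_{A'}(D).
\]
Varieties may be reducible, and their degree is the sum of the degrees of their irreducible components.

\begin{definition}
Let $E\ge1$ be an integer. A variety $X\subseteq\C^d$ of pure dimension is \emph{$E$-defined} if there is a subset of $\Pc_E$ whose common zero set has all the irreducible components of $X$ among its own.
\end{definition}

Let $X$ have pure dimension $j$. We use the following bounds, due to Chardin~\cite{Ch} and to Chardin and Philippon~\cite[Corollaire 3]{CP} respectively (see also~\cite{AV}):
\begin{align}
h_X(D)&\le\deg X\binom{D+j}{j},\label{upper}\\
h_X(D)&\ge\deg X\binom{D-dE+j}{j}\quad\text{if $X$ is $E$-defined and $D>dE$.}\label{lower}
\end{align}
These are the projective statements applied to the closure of $X$. In~\eqref{lower} we have replaced their shift $(d-j)(E-1)$ by the larger $dE$. To compare the two bounds, note that
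\begin{equation}\label{binom}
\binom{D-e+j}{j}\ge\Big(1-\frac{je}{D}\Big)\binom{D+j}{j},\qquad 0\le e\le D.
\end{equation}
Finally, for integers $n\ge1$,
\begin{equation}\label{count}
\#(X\cap Q_n)\le(3n)^j\deg X,\qquad \#\{x\in Y\cap Q_n:p(x)=0\}\le D(3n)^{j-1}\deg Y,
\end{equation}
where $Y$ is irreducible of dimension $j\ge1$ and $p\in\Pc_D$ does not vanish identically on $Y$. Both follow from B\'ezout's inequality by induction on $j$, slicing each component along a nonconstant coordinate.

We write $\lesssim$ for an inequality up to a constant factor. In Subsection~\ref{sec:iso} this factor depends only on $d$. Elsewhere constants may also depend on $L$, and an unnumbered $C$ may change from line to line.

\section{Unique continuation}\label{sec:uc}
We shall multiply a sparse solution by a polynomial of small degree, chosen so that the product is concentrated on one affine subspace of dimension less than $k$. We then show that the equation forbids this.

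Polynomial multipliers, Hilbert functions of supports and B\'ezout's theorem for translated components were used by Wang~\cite{Wang} for the Laplacian. Bou-Rabee~\cite{BR} uses a multiplier to remove all the large values of a solution, together with the reduction to scalar equations by determinants. Our multiplier must keep one of the large values. Its construction belongs to the polynomial method over varieties, for which see~\cite{Walsh}.

\subsection{Isolating an affine subspace}\label{sec:iso}
The main step does not involve $L$.

\begin{proposition}\label{isolate}
Let $1\le k\le d$ and $B\ge1$. There are $\varepsilon,g\in(0,1)$ and $K,n_0\geq 1$, depending only on $d$ and $B$, with the following property. Let $n\ge n_0$ be an integer and let $(S_t)_{0\le t\le1}$ be an increasing family of subsets of $Q_n$ such that
\[
0<N:=\#S_1\le\varepsilon n^k,\qquad \#S_0\ge2^{-d}N.
\]
Then there are $s\in[0,1-g]$, a point $x\in S_s$, an affine subspace $H\ni x$ of $\C^d$ with $\dim H<k$, and a polynomial $f$ of degree at most $gn/B$, such that
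\[
|f(x)|\ge1,\qquad f=0\text{ on }S_{s+g}\setminus H,\qquad |f|\le e^{Kn}\text{ on }Q_n .
\]
\end{proposition}

We need three lemmas, in which $n$, $D$ and $E$ are integers. The first is a polynomial form of Ingham's argument for interpolation on separated sets.

\begin{lemma}\label{cover}
There is $C_0=C_0(d)\ge1$ such that, for $1\le D\le n$, every $A\subseteq Q_n$ is covered by at most $h_A(D)$ cubes $x+Q_{C_0n/D}$ with $x\in A$. In particular, $\#A\lesssim(n/D)^dh_A(D)$.
\end{lemma}

\begin{proof}
Let $M$ be the largest odd integer with $d(d+1)(M-1)\le D$, so that $M\gtrsim D$. The function $\varphi(t)=\sin(M\arcsin t)/(Mt)$ is a polynomial of degree $M-1$. It satisfies $\varphi(0)=1$ and $|\varphi(t)|\le\min(1,1/(M|t|))$ on $[-1,1]$. Hence $\Phi(y)=\prod_i\varphi(y_i/2n)^{d+1}$ lies in $\Pc_D$, and
\[
\Phi(0)=1,\qquad|\Phi(y)|\lesssim\Big(\frac{n}{D|y|_\infty}\Big)^{d+1}\quad\text{on }Q_{2n}\setminus\{0\}.
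\]
Let $A'$ be a maximal subset of $A$ whose mutual distances exceed $C_0n/D$ in the maximum norm. The cubes centred on $A'$ cover $A$. Summing over dyadic shells gives
\[
\sum_{y\in A'\setminus\{x\}}|\Phi(x-y)|\lesssim C_0^{-d-1},\qquad x\in A'.
\]
For large $C_0$, the matrix $(\Phi(x-y))_{x,y\in A'}$ is strictly diagonally dominant, hence invertible. Thus $\#A'\le h_A(D)$.
\end{proof}

The second lemma shows that, when $E$ is small compared with $n$, only affine subspaces come close to the first bound in~\eqref{count}.

\begin{lemma}\label{flat}
Let $1\le E\le n$, and let $Y$ be an irreducible $E$-defined variety of dimension $j$ which is not an affine subspace. Then
\[
\#(Y\cap Q_n)\lesssim(E/n)^{1/(d+1)}\,n^j\deg Y .
\]
\end{lemma}

\begin{proof}
Put $\Delta=\deg Y$. The stabilizer $W=\{a\in\C^d:Y+a=Y\}$ is a Zariski closed subgroup of $\C^d$, hence a linear subspace. By hypothesis $\dim W\le j-1$. We claim that
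\begin{equation}\label{translate}
\#\big(Y\cap(Y-a)\cap Q_n\big)\lesssim\Delta En^{j-1},\qquad a\notin W.
\end{equation}
Let $Y'=Y-a$. By~\eqref{count}, it suffices to find a polynomial of degree $\lesssim E$ that vanishes identically on exactly one of $Y$ and $Y'$. Let $Z$ be a common zero set of elements of $\Pc_E$ having $Y$ as a component, and let $Z'=Z-a$. If $Y\not\subseteq Z'$ or $Y'\not\subseteq Z$, one of the equations of $Z'$ or $Z$ will do. Otherwise $Y$ and $Y'$ are distinct components of $Z\cap Z'$, so $Y\cup Y'$ is $E$-defined. We then compare Hilbert functions, as in~\cite{AV}. For $D'=4d^2E$, inequalities~\eqref{upper}--\eqref{binom} give
\[
h_{Y\cup Y'}(D')\ge\frac32\Delta\binom{D'+j}{j}>h_{Y'}(D'),
\]
and this proves~\eqref{translate}.

Let $\sigma=(E/n)^{1/(d+1)}$. By Lemma~\ref{cover} with $D=\lceil\sigma n\rceil$ and by~\eqref{upper}, the set $Y\cap Q_n$ is covered by $\lesssim\Delta(\sigma n)^j$ cubes $x+Q_{C_0/\sigma}$ with $x\in Y\cap Q_n$. Assign to each $y\in Y\cap Q_n$ the centre $x$ of a cube containing it, and put $a=x-y$. The number of $y$ with $a\in W$ is $\lesssim\Delta(\sigma n)^j\sigma^{1-j}$. Every other $y$ lies in $Y\cap(Y-a)$ for some $a\in Q_{C_0/\sigma}\setminus W$. By~\eqref{translate}, there are $\lesssim\sigma^{-d}\Delta En^{j-1}$ of these. Both bounds equal $\sigma\Delta n^j$.
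\end{proof}

The third lemma controls the size of the polynomials. It is a relative version of Siegel's lemma.

\begin{lemma}\label{siegel}
Let $1\le D\le n$, $R\geq1$ and $U_0\subseteq\dots\subseteq U_R\subseteq Q_n$. Suppose that, for some $b,\beta>0$,
\[
h_{U_i\setminus U_{i-1}}(D)\le b\ \ (1\le i\le R),\qquad h_{U_0}(D)\le\beta Rb,\qquad h_{U_R}(D)-h_{U_0}(D)\ge\tfrac9{10}Rb .
\]
Then, for at least $3R/4$ indices $i$, some $p\in\Pc_D$ vanishes identically on $U_{i-1}$ but not on $U_i$, and takes on $Q_n$ integer values of modulus at most $e^{K_0n}$. Here $K_0=K_0(d,\beta)$.
\end{lemma}

\begin{proof}
The polynomials $\prod_l\binom{x_l+n}{\alpha_l}$ with $|\alpha|\le D$ form a basis of $\Pc_D$. There are at most $2^{dn}$ of them, and on $Q_n$ they take integer values in $[0,2^{2dn}]$. Put $\Omega=2^{3dn}$ and $\sigma=\lceil7(\beta+1)\rceil$. Let $\mathcal F$ be the set of their linear combinations with integer coefficients in $[0,\Omega^\sigma)$. On $Q_n$, the elements of $\mathcal F$ take integer values in $[0,\Omega^{\sigma+1})$.

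Let $\nu_i$ be the number of distinct restrictions of elements of $\mathcal F$ to $U_i$, and put $h=h_{U_0}(D)$. For any set $U$, an element of $\Pc_D|_U$ is determined by its values at $h_U(D)$ suitable points, and some $h_U(D)$ elements of our basis are independent on $U$. Therefore
\[
\nu_0\le\Omega^{(\sigma+1)h},\qquad\nu_{i-1}\le\nu_i\le\nu_{i-1}\Omega^{(\sigma+1)b},\qquad\nu_R\ge\Omega^{\sigma(h+0.9Rb)} .
\]
If $\nu_i>\nu_{i-1}$ for exactly $R'$ indices, then $\sigma(h+0.9Rb)\le(\sigma+1)(h+R'b)$. Hence
\[
R'\ge\frac{0.9\sigma-\beta}{\sigma+1}R\ge\frac34R.
\]
For each of these indices, two elements of $\mathcal F$ agree on $U_{i-1}$ but not on $U_i$. Take their difference.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{isolate}]
We take $\delta>0$ small in terms of $d$ and $B$, and then $n_0$ large in terms of $\delta$. For $-1\le j\le d$ define
\[
\delta_j=\delta^{(d+1)^{2j+2}},\qquad E_j=\lfloor\delta_jn\rfloor,\qquad\gamma_j=\delta^{\frac{d-j}{2d+2}},\qquad\kappa_j=2^{-d}\prod_{j<i\le d}\delta_i^2 .
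\]
Set $\varepsilon=\delta_d$ and $g=\gamma_{-1}=\delta^{1/2}$.

Call $j$ \emph{admissible} if there are $q\in\Pc_{E_j}$ and $t\in[0,1-\gamma_j]$ such that the sets $A_s=\{x\in S_s:q(x)\ne0\}$ satisfy
\begin{itemize}
\item[(a)] $\#A_t\ge\kappa_jN$;
\item[(b)] every irreducible component of $\cl_{E_j}(A_{t+\gamma_j})$ that meets $A_{t+\gamma_j}$ has dimension at most $j$.
\end{itemize}
The value $d$ is admissible, with $q=1$ and $t=0$, and the value $-1$ is not. Fix the least admissible $j$, together with $q$ and $t$. Write
\[
\mu=\delta_{j-1},\quad\gamma=\gamma_{j-1},\quad\kappa=\kappa_j,\quad E=E_j,\quad D=\lfloor\mu^{d+1}n\rfloor,\quad F=\lfloor\mu n/2\rfloor .
\]
Since $\delta_j=\mu^{(d+1)^2}$, the ratios $E/D$ and $D/F$ are small when $\delta$ is small.

\smallskip
\textbf{1.} For $s\in[t,t+\gamma_j]$, let $X_s$ be the union of the $j$-dimensional components of $\cl_F(A_s)$ that meet $A_s$, and let $G_s=\deg X_s$. We have $\cl_F(A_s)\subseteq\cl_E(A_{t+\gamma_j})$. By (b), every component of $X_s$ is therefore a component of $\cl_E(A_{t+\gamma_j})$. It follows that $X_s$ is $E$-defined and increases with $s$. By~\eqref{lower},
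\begin{equation}\label{Gupper}
N\ge h_{A_s}(F)\ge h_{X_s}(F)\gtrsim\mu^dG_sn^j .
\end{equation}

For $s\in[t+\gamma,t+\gamma_j]$, put $T_s=A_{s-\gamma}\setminus\cl_F(A_s\cap X_s)$. We claim that
\begin{equation}\label{Tsmall}
\#T_s<\kappa_{j-1}N=\delta_j^2\kappa N .
\end{equation}
A generic $p\in\Pc_F$ vanishing on $A_s\cap X_s$ is nonzero at every point of the finite set $A'=A_s\setminus\cl_F(A_s\cap X_s)$. Then $qp\in\Pc_{E_{j-1}}$. The points of $S_s$ and of $S_{s-\gamma}$ where $qp\ne0$ form the sets $A'$ and $T_s$ respectively. Now $\cl_{E_{j-1}}(A')\subseteq\cl_F(A_s)$, and $A'$ does not meet $X_s$. So the components of $\cl_{E_{j-1}}(A')$ meeting $A'$ have dimension at most $j-1$. If~\eqref{Tsmall} failed, $qp$ and $s-\gamma$ would make $j-1$ admissible. This proves the claim.

\smallskip
\textbf{2.} For $s\in[t+\gamma,t+\gamma_j]$, Lemma~\ref{cover}, property (a) and the definition of $T_s$ give
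\[
\mu^d\kappa N\lesssim h_{A_{s-\gamma}}(F)\le\#(A_s\cap X_s)+\#T_s .
\]
By~\eqref{Tsmall}, the last term can be absorbed. Using also~\eqref{Gupper}, we obtain
\begin{equation}\label{mass}
\#(A_s\cap X_s)\ge\tfrac12h_{A_{s-\gamma}}(F)\gtrsim\mu^d\max(\kappa N,\ G_{s-\gamma}n^j).
\end{equation}
Together with~\eqref{count} and~\eqref{Gupper}, this yields
\[
\mu^d\kappa N\lesssim G_sn^j\lesssim\mu^{-d}N .
\]
Thus $G_s$ is positive on $[t+\gamma,t+\gamma_j]$ and can double there only $\lesssim\log(1/\delta)$ times. This interval contains $\gtrsim\delta^{-1/(2d+2)}$ consecutive intervals of length $3\gamma$. On one of them, say $[s-\gamma,s+2\gamma]$, we therefore have $G_{s+2\gamma}\le2G_{s-\gamma}$.

Fix this $s$, and put $X=X_{s+2\gamma}$, $G=G_{s+2\gamma}$ and $T=T_{s+2\gamma}$. By~\eqref{mass},
\begin{equation}\label{dense}
\#(A_s\cap X)\ge2\theta Gn^j,\qquad\theta=c_1\mu^d,
\end{equation}
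where $c_1>0$ depends only on $d$.

\smallskip
\textbf{3.} Call a component $Y$ of $X$ \emph{rich} if $\#(A_s\cap Y)\ge\theta n^j\deg Y$. Since $(E/n)^{1/(d+1)}\le\mu^{d+1}$ is much smaller than $\theta$, Lemma~\ref{flat} shows that the rich components are affine subspaces $H_1,\dots,H_R$. Let $X'$ be the union of the other components, so that $\deg X'=G-R$.

By~\eqref{dense}, the rich components together contain at least $\theta Gn^j$ points of $A_s$. Hence $R\ge3^{-d}\theta G>0$. In particular $\theta n^j\le N\le\varepsilon n^k$. Since $\varepsilon<\theta$, this forces
\[
j<k.
\]
We also record that
\begin{equation}\label{unique}
\text{a polynomial in $\Pc_{2D}$ that vanishes on $A_s\cap H_i$ vanishes on $H_i$.}
\end{equation}
This is clear if $j=0$. Otherwise it follows from~\eqref{count}, because $2D(3n)^{j-1}<\theta n^j$.

\smallskip
\textbf{4.} Put $b=\binom{D+j}{j}$ and
\[
U_0=(S_1\setminus A_1)\cup T\cup(S_1\cap X'),\qquad U=U_0\cup\bigcup_{i=1}^R(H_i\cap Q_n).
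\]
If $p\in\Pc_{D-E}$ vanishes on $X'\cup T$, then $qp\in\Pc_D$ vanishes on $U_0$. If moreover $qp$ vanishes on $U$, then it vanishes on each $H_i$ by~\eqref{unique}. As $q\not\equiv0$ on $H_i$, in that case $p$ vanishes on all of $X$. Counting dimensions, and then using~\eqref{upper}--\eqref{binom}, we get
\begin{align*}
h_U(D)-h_{U_0}(D)&\ge h_X(D-E)-h_{X'}(D-E)-\#T\\
&\ge Rb-d(d+1)\frac ED\,Gb-\#T .
\end{align*}
We estimate the two error terms. Since $R\gtrsim\mu^dG$, we have $(E/D)G\lesssim\mu^{d^2}R$. Moreover,
\[
Rb\gtrsim\mu^{d+d(d+1)}Gn^j\gtrsim\mu^{d^2+3d}\kappa N,
\]
so that $Rb\ge20\kappa_{j-1}N\geq 20\,\#T$ by~\eqref{Tsmall}. For small $\delta$, therefore,
\begin{equation}\label{gain}
h_U(D)-h_{U_0}(D)\ge\tfrac9{10}Rb,\qquad h_{U_0}(D)\le N\le Rb/\kappa_{-1}.
\end{equation}

\smallskip
\textbf{5.} Add the sets $H_i\cap Q_n$ to $U_0$ one at a time, first in increasing and then in decreasing order of $i$. Since $h_{H_i}(D)=b$, by~\eqref{gain} Lemma~\ref{siegel} applies to both chains with $\beta=1/\kappa_{-1}$. For some $i$, its conclusion holds in both chains at the step where $H_i\cap Q_n$ is added. Let $H=H_i$, and let $f\in\Pc_{2D}$ be the product of the two polynomials so obtained.

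Then $f$ vanishes on $U_0$ and on $H_l\cap Q_n$ for every $l\ne i$, but not identically on $H$. Its values on $Q_n$ are integers of modulus at most $e^{2K_0n}$. By~\eqref{unique}, $|f(x)|\ge1$ for some $x\in A_s\cap H$. Also $2D\le2\delta n\le gn/B$.

It remains to prove that $f(y)=0$ for $y\in S_{s+\gamma}\setminus H$; recall that $\gamma\ge g$. This is known if $y\in U_0$. Otherwise $y\in A_{s+\gamma}\setminus T$, so $y\in\cl_F(A_{s+2\gamma}\cap X)$. Choose an affine function $\ell$ vanishing on $H$ with $\ell(y)\ne0$. The polynomial $\ell f$ vanishes on $S_1\cap X$ and has degree at most $2D+1\le F$. Hence it vanishes at $y$, and so $f(y)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
For a Laurent polynomial $P=\sum_ap_az^a$, write $P(\tau)u(x)=\sum_ap_au(x+a)$ and $P^\zeta(z)=P(\zeta z)$. By the norm of $P$ we mean $\sum_a|p_a|$. The following lemma brings in the torus cosets. It plays the role that McCoy's theorem has in the study of parallel layers in~\cite{Wang}.

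\begin{lemma}\label{operator}
Suppose that $k=k(L)\ge1$. There is $C_1=C_1(L)\geq1$ with the following property. Let $f\in\Pc_D$, let $\rho=C_1(D+1)$, and let $H\subset\C^d$ be a linear subspace with $\dim H<k$. If $Lu=0$ on $Q_\rho$, then
\[
|f(0)u(0)|\le e^\rho\max_{Q_\rho\setminus H}|fu| .
\]
\end{lemma}

\begin{proof}
Let $P_i$ be the $m\times m$ minors of $\widehat L$, whose common zero set is $V$. Fix $r\geq1$ such that the minors of every order have exponents in $Q_r$. By Cramer's rule, $P_i(\tau)u=0$ on $Q_{\rho-r}$. For any $P$,
\[
P(\tau)(fu)=f\,P(\tau)u+\sum_ap_a\big(f(\cdot+a)-f\big)\,u(\cdot+a),
\]
and $f(\cdot+a)-f$ has lower degree than $f$. By induction on $D$, every product $\Pi$ of $D+1$ of the $P_i$, with repetitions allowed, satisfies $\Pi(\tau)(fu)=0$ on $Q_{\rho-(D+1)r}$.

Put $\Lambda=H\cap\Z^d$, $w=fu\mathbf 1_\Lambda$ and $\eta=\max_{Q_\rho\setminus H}|fu|$. Since $\Z^d/\Lambda$ is torsion free,
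\[
\Gamma=\{\zeta\in(\C^*)^d:\zeta^a=1\text{ for all }a\in\Lambda\}
\]
is a connected algebraic subgroup of codimension $\operatorname{rank}\Lambda<k$. Let $\Gamma_0$ be its compact subgroup where all $|\zeta_i|=1$. For $\zeta\in\Gamma_0$ we have $\zeta^xw(x)=w(x)$, and hence $\Pi^\zeta(\tau)w(x)=\zeta^{-x}\Pi(\tau)w(x)$. As $|fu-w|\le\eta$ on $Q_\rho$, it follows that
\begin{equation}\label{twist}
|\Pi^\zeta(\tau)w|\le C^{D+1}\eta\quad\text{on }Q_{\rho-(D+1)r},\qquad\zeta\in\Gamma_0 .
\end{equation}

For $v\in Q_r$, let $P_{i,v}$ be the sum of the terms of $P_i$ with exponents in $v+\Lambda$. These Laurent polynomials have no common zero $z\in(\C^*)^d$, since such a zero would give $z\Gamma\subseteq V$, contrary to the definition of $k$. By the Nullstellensatz,
\[
1=\sum_{i,v}g_{i,v}P_{i,v}
\]
for some Laurent polynomials $g_{i,v}$. Only finitely many families $(P_{i,v})$ arise as $H$ varies. We may therefore bound the norms and exponents of the $g_{i,v}$ independently of $H$.

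The Haar measure of $\Gamma_0$ has Fourier coefficients $\mathbf 1_\Lambda$. By Carath\'eodory's theorem, with $\nu=2\#Q_{2r}+1$, there are $\zeta_1,\dots,\zeta_\nu\in\Gamma_0$ and weights $\omega_l\ge0$ of sum $1$ such that $\sum_l\omega_l\zeta_l^a=\mathbf 1_\Lambda(a)$ on $Q_{2r}$. Then $P_{i,v}=\sum_l\omega_l\zeta_l^{-v}P_i^{\zeta_l}$, and so
\[
1=\Psi_1+\dots+\Psi_\nu,\qquad\Psi_l=\sum_i\Big(\sum_v\omega_l\zeta_l^{-v}g_{i,v}\Big)P_i^{\zeta_l}.
\]
Raise this identity to the power $\nu D+1$. Every term contains some $\Psi_l^{D+1}$ as a factor. Thus $1$ is a combination of the products $\Pi^{\zeta_l}$, whose coefficients are Laurent polynomials with exponents in $Q_{C(D+1)}$ and total norm at most $C^{D+1}$. Apply this identity to $w$ at the origin. For $C_1$ large, \eqref{twist} gives $|w(0)|\le e^\rho\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(i) We may assume $k\ge1$ and $|u(0)|=1$. Take $\varepsilon,g,K,n_0$ from Proposition~\ref{isolate} with $B=6C_1$. Put $C_*=2+3K/g$ and
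\[
\Sigma_\rho=\{x\in Q_\rho:|u(x)|\ge e^{-C_*\rho}\},\qquad\rho\ge0 .
\]
These sets increase with $\rho$ and contain the origin. It suffices to show that $\#\Sigma_n\ge cn^k$ for a small $c\in(0,\varepsilon)$ depending only on $L$.

Suppose not, and replace $n$ by the least positive integer for which this inequality fails. Then $n>c^{-1/k}$, so $n$ is as large as we need. With $n'=\lceil n/2\rceil$, minimality gives $\#\Sigma_{n'}\ge2^{-k}\#\Sigma_n$. Proposition~\ref{isolate} therefore applies to $S_t=\Sigma_{n'+t(n-n')}$, and provides $s$, $x$, $H$ and $f$.

Let $\rho=n'+s(n-n')$ and $\rho'=\rho+g(n-n')$. Then $\rho+gn/3\le\rho'\le n$, and $x+Q_{gn/3}\subseteq Q_{\rho'}$. At a point $y\in Q_{\rho'}\setminus H$, either $y\in S_{s+g}$ and $f(y)=0$, or else $|u(y)|<e^{-C_*\rho'}$. In both cases $|f(y)u(y)|\le e^{Kn-C_*\rho'}$. Since $C_1(\deg f+1)\le gn/3$, Lemma~\ref{operator}, centred at $x$, yields
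\[
e^{-C_*\rho}\le|f(x)u(x)|\le e^{gn/3+Kn-C_*\rho'} .
\]
Hence $C_*\le1+3K/g$, a contradiction.

(ii) Let $z_0\Gamma\subseteq V$ be a torus coset of codimension $k$. Restriction of characters to $\Gamma$ defines a surjective homomorphism $\pi\colon\Z^d\to\Z^{d-k}$. The matrix $\sum_aL_az_0^a\zeta^{\pi(a)}$ has rank less than $m$ for every $\zeta\in(\C^*)^{d-k}$, and hence over the field $\C(\zeta)$. Clearing denominators, we find in its kernel a nonzero Laurent polynomial $\sum_y\phi(y)\zeta^{-y}$ with $\phi(y)\in\C^m$. Comparing coefficients gives
\[
\sum_aL_az_0^a\,\phi(y+\pi(a))=0,\qquad y\in\Z^{d-k}.
\]
Thus $u(x)=z_0^x\phi(\pi(x))$ is a nonzero solution supported in finitely many cosets of $\ker\pi$. A translate of it is nonzero at the origin.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{nn}]
Write a torus coset of dimension $\nu$ as $z_i=w_i\chi_i(\zeta)$, where the characters $\chi_i$ generate a group of rank $\nu$. The inversions $z_i\mapsto z_i^{-1}$ preserve $V$, so we may assume that no two nontrivial $\chi_i$ are inverse to each other. Group the indices with $\chi_i\ne1$ into classes according to $\chi_i$. There are at least $\nu$ classes. By independence of characters, the coset lies in $V$ exactly when
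\begin{equation}\label{classes}
\sum_{i\in I}a_iw_i=\sum_{i\in I}a_iw_i^{-1}=0\ \text{ for each class }I,\qquad\sum_{\chi_i=1}a_i(w_i+w_i^{-1})=\lambda .
\end{equation}
The equations for a class have no solution if it is a singleton. For a pair $\{i,l\}$ they are solvable if and only if $a_i^2=a_l^2$. So every class contains a block, and the classes omit an index if $\lambda\ne0$.

Conversely, the equations for a triple, say $\{1,2,3\}$, are always solvable. Take $(a_1w_1,a_2w_2,a_3w_3)=(1,y,-1-y)$, where $y$ is a root of
\[
a_1^2y(1+y)+a_2^2(1+y)-a_3^2y;
\]
neither $0$ nor $-1$ is a root. The last equation in~\eqref{classes} is solvable whenever its sum is nonempty or $\lambda=0$. Assigning independent characters to the blocks thus gives a coset of the stated dimension.
\end{proof}

\section{The Liouville theorem}\label{sec:liou}
In this section $L$ is the Laplacian of a periodic network. Theorem~\ref{main} bounds the exponential growth rate of a harmonic function with a sparse set of large values. To pass from this bound to constancy we follow the scheme of~\cite{BLMS} and of the appendix to~\cite{BCG}, which combines polynomial approximation with a discrete Remez inequality; see also~\cite{AKS}. We include the short version that we need, valid in every dimension.

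\subsection{Propagation of smallness}

\begin{lemma}\label{remez}
There is $C_2=C_2(d)\ge2$ with the following property. Let $r,D$ be integers with $1\le D\le r/C_2$, and let $p\colon\C^d\to\C^m$ be a polynomial of degree less than $D$. If $|p|\le1$ on at least half of $Q_r$, then $|p|\le C_2^D$ on $Q_r$.
\end{lemma}

\begin{proof}
A subset of $[-r,r]\cap\Z$ of density at least $2^{-d-1}$ contains $D$ points with consecutive gaps at least $c_dr/D$. By Lagrange interpolation, a bound at these points for a polynomial of degree less than $D$ extends to $[-r,r]$ with loss at most
\[
\Big(\frac{2D}{c_d}\Big)^{D-1}\sum_{i=0}^{D-1}\frac1{i!\,(D-1-i)!}\le C^D .
\]
Apply this successively in the directions $e_1,\dots,e_d$. At step $i$, replace the current set, which has density at least $2^{-i}$, by the union of the lines in direction $e_i$ on which it has density at least $2^{-i-1}$. The new set has density at least $2^{-i-1}$, and it is a union of full lines in each of the directions $e_1,\dots,e_i$. After $d$ steps it is all of $Q_r$.
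\end{proof}

Write $\partial_iu=u(\cdot+e_i)-u$. Every vertex is joined to its translate by $e_i$ by a path of bounded length. The Caccioppoli inequality therefore gives, for harmonic $u$,
\[
\|\partial_iu\|_{\ell^2(y+Q_\rho)}\le C\sigma^{-1}\|u\|_{\ell^2(y+Q_{\rho+\sigma})},\qquad\rho\ge0,\ \sigma\ge1 .
\]
Since $\partial_iu$ is again harmonic, we may iterate with $\sigma=R/D$ and obtain
\begin{equation}\label{deriv}
|\partial^\alpha u(y)|\le(CD/R)^D(3R)^{d/2}\max_{y+Q_R}|u|,\qquad 1\le|\alpha|=D\le R .
\end{equation}

\begin{lemma}\label{propagate}
There is an integer $J=J(L)\geq1$ with the following property. Let $r,D$ be as in Lemma~\ref{remez}. If $u$ is harmonic and $|u|\le1$ on at least half of $Q_r$, then
\[
|u(0)|\le C_2^D+Cr^{d/2}C_2^{-D}\max_{Q_{(J+1)r}}|u| .
\]
\end{lemma}

\begin{proof}
Let $y_0=(-r,\dots,-r)$ and $p(y)=\sum_{|\alpha|<D}\partial^\alpha u(y_0)\binom{y-y_0}{\alpha}$. All differences of $u-p$ of order less than $D$ vanish at $y_0$. Summing $D$ times along monotone lattice paths from $y_0$, and using~\eqref{deriv} with $R=Jr$, we get
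\[
\eta:=\max_{Q_r}|u-p|\le\binom{2dr}{D}\max_{|\alpha|=D}\max_{Q_r}|\partial^\alpha u|\le(C/J)^D(3Jr)^{d/2}\max_{Q_{(J+1)r}}|u|,
\]
with $C$ independent of $J$. Lemma~\ref{remez} gives $|u(0)|\le C_2^D(1+\eta)+\eta$. It remains to choose $J\ge CC_2^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{liouville}}
Let $M(n)=\max(1,\max_{Q_n}|u|)$ for real $n\geq1$. Fix a small $\eta\in(0,1)$, let $C$ be the constant of Theorem~\ref{main}, and put $\ell=\lfloor\eta n/C\rfloor$. For $x\in Q_n$, at least $\ell^k/C$ points $y\in x+Q_\ell\subseteq Q_{2n}$ satisfy $|u(y)|\ge e^{-\eta n}|u(x)|$. If $c$ is small in terms of $\eta$ and $n$ is large, one of these points has $|u(y)|\le1$. Hence
\begin{equation}\label{growth}
M(n)\le e^{\eta n}\qquad\text{for all large }n .
\end{equation}

Now let $r=\lfloor n/(2J+2)\rfloor$. If $c$ is small and $n$ is large, then $|u|\le1$ on at least half of $x+Q_r$ for every $x\in Q_n$. By Lemma~\ref{propagate},
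\[
M(n)\le C_2^D+C_2^{-D}M',\qquad M'=Cn^{d/2}M(3n/2),
\]
for every integer $1\le D\le r/C_2$. If $\eta$ is small enough in terms of $L$, then~\eqref{growth} permits the choice $D=\lceil\log M'/(2\log C_2)\rceil$. This gives
\[
\log M(n)\le C\log n+\tfrac12\log M(3n/2)\qquad\text{for all large }n.
\]
Iterate this inequality. By~\eqref{growth}, the remainder after $i$ steps is at most $\eta(3/4)^in$, which tends to zero. Thus $\log M(n)\le C\log n$, and $u$ has polynomial growth.

Letting $R\to\infty$ in~\eqref{deriv}, we see that all differences of $u$ of sufficiently high order vanish. So $u$ is a polynomial map on $\Z^d$. By Lemma~\ref{remez} it is bounded, and hence independent of $x$. As a function on the network it then takes finitely many values. The maximum principle, applied to its real and imaginary parts, shows that it is constant.\qed

\end{document}
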